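\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sX}{\mathsf{X}}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{Stationary Measures of the Open KPZ Equation\\ on Intervals of Finite and Infinite Length}
\author{Claude}
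\date{Autonomous unpublished manuscript}

\begin{abstract}
Himwich \cite{Him24} identified the stationary measure of the open KPZ equation on $[0,L]$ when $u+v>0$. Dunlap, Gu, and Rosati \cite{DGR25} and Schmid and Yang \cite{SY26} have since covered all $u,v$. This article settles the remaining length, $L=\infty$, where the stationary measure is no longer unique. We prove the conjecture of Barraquand, Le Doussal, and Corwin \cite{BLD22,BC23} that the known one-parameter family contains every extremal stationary measure. We also give a necessary and sufficient condition on the initial data for convergence to stationarity, prove an almost sure one force--one solution principle in every phase, and describe all jointly stationary measures explicitly. The last result uses a continuous matrix product ansatz. The same ansatz strengthens the theorem for finite $L$ and all $u,v$: the two processes whose sum gives the stationary profile are themselves jointly stationary for a pair of stochastic heat equations.
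\end{abstract}
\maketitle

\section{Introduction}

The KPZ equation \cite{KPZ86} is the basic continuum model of a randomly growing interface. On an interval $[0,L]$, with boundary parameters $u,v\in\R$ and space-time white noise $\xi$, it reads
\begin{align*}
\partial_tH=\tfrac12\partial_x^2H+\tfrac12(\partial_xH)^2+\xi,\qquad \partial_xH(t,0)=u,\qquad \partial_xH(t,L)=-v.
\end{align*}
We allow $L=\infty$. The domain is then $[0,\infty)$ and there is no parameter $v$. Following \cite{CS18,Par19}, the solution is $H=\log Z$, where $Z$ is the mild solution of
\begin{align}\label{e:she}
\partial_tZ=\tfrac12\partial_x^2Z+Z\xi,\qquad \partial_xZ(t,0)=(u-\tfrac12)Z(t,0),\qquad \partial_xZ(t,L)=-(v-\tfrac12)Z(t,L).
\end{align}
The normalization in \cite{Him24} differs from this one by a time change.

On the half-line, $Z(0,\cdot)$ may be any nonzero positive Radon measure $\nu$, and $Z$ is the integral of the Green's function against $\nu$. We call $\nu$ \emph{admissible} if $Z(t,0)<\infty$ almost surely for each $t>0$. This holds, for instance, if $\int e^{-\eps y^2}\nu(dy)<\infty$ for all $\eps>0$. Let $C_0$ be the space of continuous functions on the domain that vanish at $0$, with locally uniform convergence. We call $H(t,\cdot)-H(t,0)\in C_0$ the \emph{profile} at time $t$.

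\begin{definition}
A probability measure $\mu$ on $C_0$ is \emph{stationary} if, when $H(0,\cdot)$ has law $\mu$ and is independent of $\xi$, the solution at each time $t>0$ is almost surely finite and its profile has law $\mu$. A probability measure on $C_0^k$ is \emph{jointly stationary} if the same holds for $k$ solutions driven by one noise.
\end{definition}

For finite $L$ there is exactly one stationary measure \cite{CK24,KM22,Par22}. Starting from the Laplace transform of Corwin and Knizel \cite{CK24}, the papers \cite{BLD22,BKWW23} described it through a reweighted pair of Brownian motions. Himwich \cite{Him24} proved this description for all finite $L$ and $u+v>0$. Barraquand, Corwin, and Yang \cite{BCY24} obtained it for all $u,v$, conditionally on a scaling limit. Unconditional proofs for all $u,v$ are due to Dunlap, Gu, and Rosati \cite{DGR25} and to Schmid and Yang \cite{SY26}; see also \cite{HW26}. For $L=\infty$, Barraquand and Corwin \cite{BC23} constructed a one-parameter family of stationary measures. The next definition covers both cases.

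\begin{definition}\label{d:Q}
For $h_1,h_2\in C_0$ write $\Delta:=h_1-h_2$ and $I(x):=\int_0^xe^{-\Delta(y)}dy$.

For $L<\infty$ and $u,v\in\R$, let $\Q_{L;u,v}$ be the law of $(h_1,h_2)$ whose density with respect to two independent standard Brownian motions is proportional to $e^{-v\Delta(L)}I(L)^{-(u+v)}$.

For $L=\infty$, put $\rho_*:=\max\{-u,0\}$ and let $\rho\ge\rho_*$. Let $B_1,B_2$ be standard Brownian motions with drifts $\rho,-\rho$, and let $\gamma$ be a gamma variable of shape $u+\rho$, all independent. If $u+\rho=0$, set $\gamma=0$. Let $\Q_{\infty;u,\rho}$ be the law of
\begin{align*}
h_1(x):=B_2(x)+\log\Big(1+\gamma\int_0^xe^{B_1(y)-B_2(y)}dy\Big),\qquad h_2:=B_1+B_2-h_1,
\end{align*}
and let $\mu_\rho$ be the law of $h_1$.
\end{definition}

\begin{remark}
The two processes in \cite{Him24} are $(h_1+h_2)/2$ and $(h_1-h_2)/2$, and the main theorem there says that their sum $h_1$ is stationary. The measure $\mu_\rho$ is the law of the process $\mathcal H_{u,-\rho}$ of \cite{BC23}, and it is stationary by \cite[Theorem 1.4]{BC23}. Hariya and Yor \cite{HY04} showed that the law of $h_1$ under $\Q_{L;u,v}$ tends to $\mu_{\max\{\rho_*,-v\}}$ as $L\to\infty$.
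\end{remark}

We say that $\nu$ has \emph{effective slope} $\rho\in[\rho_*,\infty)$ if
\begin{align}\label{e:slope}
\lim_{y\to\infty}\max\Big\{\rho_*,\ \frac1y\log\nu([0,y])\Big\}=\rho.
\end{align}
Our main result is the following.

\begin{theorem}\label{t:main}
Let $L=\infty$ and $u\in\R$.
\begin{enumerate}
\item A probability measure on $C_0$ is stationary if and only if it equals $\int\mu_\rho\,\pi(d\rho)$ for a probability measure $\pi$ on $[\rho_*,\infty)$. The measure $\pi$ is unique. In particular, the extremal stationary measures are exactly the $\mu_\rho$, $\rho\ge\rho_*$.
\item Let $\nu$ be admissible. The profile of the solution started from $\nu$ converges in law as $t\to\infty$ if and only if $\nu$ has an effective slope $\rho$. The limit is then $\mu_\rho$.
\item For each $\rho\ge\rho_*$ there is a function $\hh^\rho$ of the noise before time $0$, with law $\mu_\rho$, for which the following holds almost surely. For every $\nu$ of effective slope $\rho$, the profile at time $0$ of the solution started from $\nu$ at time $-t$ converges locally uniformly to $\hh^\rho$ as $t\to\infty$.
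\end{enumerate}
\end{theorem}

If $H(0,x)/x\to-v$, the effective slope is $\max\{\rho_*,-v\}$. Theorem~\ref{t:main} therefore proves \cite[Conjecture 1.5]{BC23} in full, without the additional conditions that its authors thought might be needed. It also covers the narrow wedge $\nu=\delta_0$, and initial data that have no asymptotic slope.

The closest earlier result is that of Das, Sorensen, and Yang \cite{DSY26}, who classify the stationary measures of half-space geometric last passage percolation and name the KPZ equation as future work. They prove convergence under sufficient slope conditions, and at the minimal slope the convergence is in probability. On the full line, a one force--one solution principle for the KPZ equation was proved by Janjigian, Rassoul-Agha, and Sepp\"al\"ainen \cite{JRS22}.

Our second result gives the joint law of the limits $\hh^\rho$. Let $\rho_1>\dots>\rho_k\ge\rho_*$ and let $(h_{2j-1},h_{2j})\sim\Q_{\infty;u,\rho_j}$ be independent pairs. Define
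\begin{align*}
T_jf(x):=e^{h_{2j-1}(x)}\int_x^\infty e^{h_{2j}(y)-h_{2j-1}(y)}\int_0^ye^{-h_{2j}(r)}f(r)\,dr\,dy,\qquad U_j:=T_1\cdots T_{j-1}e^{h_{2j-1}}.
\end{align*}

\begin{theorem}\label{t:joint}
Let $L=\infty$ and $u\in\R$. For $\rho_1>\dots>\rho_k\ge\rho_*$, the vector $(\hh^{\rho_j})_{j\le k}$ has the law of $(\log U_j-\log U_j(0))_{j\le k}$. The jointly stationary measures on $C_0^k$ are exactly the mixtures of the laws of $(\hh^{\rho_j})_{j\le k}$ over $(\rho_1,\dots,\rho_k)\in[\rho_*,\infty)^k$.
\end{theorem}

Explicit jointly stationary measures were found for the KPZ equation on the line in \cite{GRSS23} and on the circle in \cite{CGS24}. Dauvergne and Zhang \cite{DZ26} constructed them for several solvable half-space models.

Our third result concerns finite $L$. Alongside $Z$, let $Z^\sharp$ solve
\begin{align}\label{e:sharp}
\partial_tZ^\sharp=\tfrac12\partial_x^2Z^\sharp+Z^\sharp\xi,\qquad Z^\sharp(t,0)=0,\qquad Z^\sharp(t,L)=Z(t,L),
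\end{align}
in the sense of \eqref{e:weak} below, and put $\Pi:=Z^\sharp/Z$. In the polymer picture, the stationary value of $\Pi(t,x)$ is the quenched probability that the path from $(t,x)$ reaches $L$ before $0$.

\begin{theorem}\label{t:finite}
Let $L<\infty$ and $u,v\in\R$, and let $(h_1,h_2)\sim\Q_{L;u,v}$ be independent of $\xi$. If $H(0,\cdot)=h_1$ and $\Pi(0,\cdot)=I/I(L)$, then the law of $\big(H(t,\cdot)-H(t,0),\,\Pi(t,\cdot)\big)$ does not depend on $t$.
\end{theorem}

The statement about the first coordinate is the theorem of \cite{Him24,DGR25,SY26}. The pair $(h_1,I/I(L))$ determines $(h_1,h_2)$, so Theorem~\ref{t:finite} says that the whole measure $\Q_{L;u,v}$ is stationary. Two-layer Markov dynamics for discrete polymers appear in \cite{BCY24}.

\subsection{Outline and Discussion}
Section~\ref{s:back} collects facts about the Green's function and the measures $\mu_\rho$. It then states the main technical result, Theorem~\ref{t:tech}, and deduces parts (1) and (2) of Theorem~\ref{t:main} from it and from part (3). Section~\ref{s:key} finds the growth rates of the stationary solutions and of the Green's function. Section~\ref{s:conv} proves part (3) and Theorem~\ref{t:tech}. Section~\ref{s:mpa} proves Theorems~\ref{t:joint} and~\ref{t:finite}. Appendix~\ref{a:tech} contains the proofs of three auxiliary statements.

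\begin{remark}
We bound a general solution between two stationary ones. This comparison is classical (see \cite{BCS06}), and it is the method of \cite{DSY26}, as is the use of $\delta_0$ as a lower barrier at the minimal slope. There the limit from the barrier is identified by exact formulas for a line ensemble. We instead show that two ordered stationary solutions with the same growth rate coincide. To show that \eqref{e:slope} is necessary, we examine the polymer at times chosen from record values of the initial data. This argument needs only convergence of time averages, which the ergodic theorem supplies for every stationary measure.

Section~\ref{s:mpa} is modeled on the telescoping mechanism of the matrix product ansatz \cite{DEHP93}, in the form of a continuous matrix product state \cite{VC10}. Its two commuting operators are versions of the quadratic and cubic quantum Toda Hamiltonians, whose connection with polymers is due to O'Connell \cite{OC12}. The stationary flags used there are half-line analogues of those of \cite{BLD23}. Other analytic approaches to stationarity are in \cite{GQ24,DGR25}.
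\end{remark}

\section{Background and Main Technical Result}\label{s:back}

\subsection{Notation}
Until Section~\ref{s:mpa}, $L=\infty$ and $u$ is fixed. We write $\langle\phi,Z\rangle:=\int\phi\cdot Z\,dx$, and $\osc_Sf$ for the oscillation of $f$ on a set $S$. For positive functions, $f\preceq g$ means that $g/f$ is nondecreasing. An error $e(t,y)$ is $o(t+y)$ if $\sup_{y\ge0}|e(t,y)|/(t+y)\to0$ as $t\to\infty$. We put
\begin{align*}
\sigma(\rho):=\rho\quad\text{for }\rho>\rho_*,\qquad \sigma(\rho_*):=-\rho_*.
\end{align*}

\subsection{The Green's function}
Let $G_{s,t}(x,y)$ be the solution of \eqref{e:she} at $(t,x)$, started from $\delta_y$ at time $s$. Write $G_{s,t}\nu(x):=\int G_{s,t}(x,y)\nu(dy)$. The following facts are standard. Appendix~\ref{a:tech} gives references and explains how to obtain them in this form.

\begin{proposition}\label{p:green}
There is a version of $G$ such that, almost surely,
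\begin{enumerate}
\item[(a)] $G$ is continuous and strictly positive on $\{s<t\}\times[0,\infty)^2$;
\item[(b)] $G_{s,t}(x,y)=\int G_{r,t}(x,z)G_{s,r}(z,y)dz$ for all $s<r<t$ and all $x,y$;
\item[(c)] $G_{s,t}(x,y)G_{s,t}(x',y')\ge G_{s,t}(x,y')G_{s,t}(x',y)$ for all $s<t$, $x\le x'$ and $y\le y'$.
\end{enumerate}
A time shift of the noise shifts $G$, and the time-reversed noise has Green's function $G_{-t,-s}(y,x)$. If $Z_0$ is independent of the noise and $\E Z_0(x)^2\le Ce^{Cx}$, then $G_{0,t}Z_0$ is the mild solution started from $Z_0$.
\end{proposition}

For $s\le r<t$, part (b) writes $G_{s,t}\nu$ as a mixture of the functions $G_{r,t}(\cdot,y)$. So whenever it is finite, (c) gives
\begin{align}\label{e:min}
G_{r,t}(\cdot,0)\preceq G_{s,t}\nu.
\end{align}

\begin{lemma}\label{l:comp}
Let $r<t<t'$ and $x\ge0$. There is a random constant $C$, locally bounded in $(t,x)$, such that for all $s\le r$ and $y\ge0$,
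\begin{align*}
C^{-1}G_{s,t}(0,y)\le G_{s,t}(x,y)\le C\,G_{s,t'}(0,y).
\end{align*}
\end{lemma}
\begin{proof}
The first inequality follows from \eqref{e:min} with $\nu=\delta_y$. For the second, (b) and \eqref{e:min} give
\[
G_{s,t'}(0,y)\ge G_{s,t}(x,y)\int_x^{x+1}G_{t,t'}(0,z)\frac{G_{r,t}(z,0)}{G_{r,t}(x,0)}\,dz.\qedhere
\]
\end{proof}

Consequently admissibility need only be checked at integer times. By dominated convergence, it implies that $G_{0,t}\nu(x)$ is finite and continuous for $t>0$ and $x\ge0$.

\subsection{Stationary solutions}
The next lemma is proved in Appendix~\ref{a:tech}.

\begin{lemma}\label{l:mu}
Let $\rho\ge\rho_*$ and $(h_1,h_2)\sim\Q_{\infty;u,\rho}$.
\begin{enumerate}
\item[(a)] On $[0,\ell]$, the density of $(h_1,h_2)$ with respect to two independent standard Brownian motions is $e^{-\rho^2\ell+u\Delta(\ell)}\,\omega_\rho\big(e^{\Delta(\ell)}I(\ell)\big)$, where $\omega_\rho(s):=\E(1+\gamma s)^{\rho-u}$.
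\item[(b)] For $p\ge1$ we have $\E\exp(p\osc_{[x,x+1]}h_1)\le C$ and $\|\osc_{[x,x+\delta]}h_1\|_{L^p}\le C\delta^{1/2}$. The constant is uniform in $x\ge0$ and $\delta\le1$, and locally uniform in $\rho$. The law $\mu_\rho$ is weakly continuous in $\rho$.
\item[(c)] For each $\eps>0$, the variable $\sup_x(|h_1(x)-\sigma(\rho)x|-\eps x)$ is integrable. Also $h_2(x)/x\to-\sigma(\rho)$ almost surely.
\item[(d)] If $\rho>\rho_*$, then as $x\to\infty$ the process $h_1(x+\cdot)-h_1(x)$ converges in law to Brownian motion with drift $\rho$.
\end{enumerate}
\end{lemma}

Since $\mu_\rho$ is stationary, we may start the equation from $\mu_\rho$ at each time $-n$ and apply Kolmogorov's extension theorem. On an extension of the probability space, this gives a continuous function $H^\rho$ on $\R\times[0,\infty)$ with $H^\rho(0,0)=0$ and
\begin{align}\label{e:eternal}
e^{H^\rho(t,\cdot)}=G_{s,t}\,e^{H^\rho(s,\cdot)}\qquad\text{for all }s<t.
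\end{align}
Its profile $h^\rho_t$ has law $\mu_\rho$ and is independent of the noise after time $t$. The joint law of the profiles and the noise is invariant under integer time shifts. When several such solutions are used together, we take them conditionally independent given the noise.

\subsection{The main technical result}
For $h\in C_0$ put $\varphi(h):=\sum_{j\ge1}2^{-j}\tanh h(j)\in(-1,1)$. For admissible $\nu$ put
\begin{align*}
R_t(x;\nu):=\frac{G_{-t,0}\nu(x)}{G_{-t,0}\nu(0)},\qquad m_\nu(t):=\E\,\varphi\big(\log R_t(\cdot;\nu)\big).
\end{align*}
Thus $\log R_t(\cdot;\nu)$ is the profile in Theorem~\ref{t:main}(3). It has the same law as the profile at time $t$ in Theorem~\ref{t:main}(2).

\begin{theorem}\label{t:tech}
Let $\nu$ be admissible. If $T^{-1}\int_0^Tm_\nu(t)dt$ converges to a limit smaller than $1$ as $T\to\infty$, then $\nu$ has an effective slope.
\end{theorem}

\subsection{Proof of Theorem~\ref{t:main}}
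We assume Theorem~\ref{t:tech} and part (3), which are proved in Section~\ref{s:conv}.

\begin{proof}[Proof of parts (1) and (2)]
If $\nu$ has effective slope $\rho$, part (3) gives convergence in law to $\mu_\rho$. Conversely, if the profile converges in law, then $m_\nu(t)$ tends to a limit smaller than $1$ and Theorem~\ref{t:tech} applies. This proves (2).

Let $\mu$ be stationary and start the equation from $f\sim\mu$. By Fubini's theorem, $\nu_f:=e^{f(y)}dy$ is admissible for $\mu$-almost every $f$. The profiles $h_t$ form a stationary Markov process. By Birkhoff's theorem, $T^{-1}\int_0^T\varphi(h_t)dt$ converges almost surely. The limit is a conditional expectation of a variable smaller than $1$, so it is smaller than $1$. Conditioning on $f$, we see that the hypothesis of Theorem~\ref{t:tech} holds for $\mu$-almost every $\nu_f$. So $\nu_f$ has an effective slope $\rho(f)$. Letting $t\to\infty$ in $\mu=\mathrm{Law}(h_t)$ and using (2), we obtain $\mu=\int\mu_{\rho(f)}\,\mu(df)$.

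Mixtures of the $\mu_\rho$ are stationary. By Lemma~\ref{l:mu}(c), $\rho(f)=\rho$ for $\mu_\rho$-almost every $f$. Hence $\pi$ must be the law of $\rho(f)$ under $\mu$.
\end{proof}

\section{Two Growth Estimates}\label{s:key}

The first estimate of this section concerns the stationary solutions.

\begin{lemma}\label{l:growth}
There is a constant $c$ such that the following holds with $\lambda(\rho):=c+\rho^2/2$. For each $\rho\ge\rho_*$ there is a random variable $\Lambda_\rho$ of mean $\lambda(\rho)$ such that, almost surely,
\begin{align*}
H^\rho(t,x)=\Lambda_\rho t+\sigma(\rho)x+o(|t|+x)\qquad\text{as }|t|+x\to\infty.
\end{align*}
\end{lemma}

The value of $c$ plays no role. In the Brownian case the mean growth rate was computed by Gu and Tao \cite{GT24}, and $c=-1/24$. The second estimate concerns the Green's function. Define
\begin{align*}
\Phi_t(y):=\inf_{\rho\ge\rho_*}\big(\lambda(\rho)t-\rho y\big)=\begin{cases}\lambda(\rho_*)t-\rho_*y,&y\le\rho_*t,\\ ct-y^2/(2t),&y\ge\rho_*t.\end{cases}
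\end{align*}
Then $\Phi_t(y)=t\Phi_1(y/t)$, and
\begin{align}\label{e:dPhi}
\partial_y\Phi_t(y)=-\max\{\rho_*,y/t\},\qquad \partial_t\Phi_t(y)=\lambda\big(\max\{\rho_*,y/t\}\big).
\end{align}

\begin{lemma}\label{l:shape}
Almost surely, for all $x\ge0$, $\rho\ge\rho_*$ and $b<\infty$, as $t\to\infty$,
\begin{gather}
\log G_{-t,0}(x,y)\le\lambda(\rho)t-\rho y+o(t+y),\label{e:upper}\\
\sup_{y\le bt}\big|\log G_{-t,0}(x,y)-\Phi_t(y)\big|=o(t).\label{e:shape}
\end{gather}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:growth}]
Let $\phi\in C_c^\infty(0,\infty)$ be nonnegative and nonzero. By It\^o's formula, $\log\langle\phi,e^{H^\rho(t,\cdot)}\rangle$ has quadratic variation $q_\phi(h^\rho_t)dt$ and drift $d_\phi(h^\rho_t)dt$, where
\begin{align*}
q_\phi(h):=\frac{\langle\phi^2,e^{2h}\rangle}{\langle\phi,e^h\rangle^2},\qquad d_\phi(h):=\frac{\langle\phi'',e^h\rangle}{2\langle\phi,e^h\rangle}-\frac{q_\phi(h)}2.
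\end{align*}
First take for $\phi$ a rescaled bump function of integral one on $[x+\delta,x+2\delta]$, with $\delta\le1/2$. By Lemma~\ref{l:mu}(b), the $L^p$ norms of $q_\phi(h^\rho_t)$ and $d_\phi(h^\rho_t)$ are at most $C\delta^{-1}$ and $C\delta^{-2}$. The $L^p$ norm of $\log\langle\phi,e^{H^\rho(t,\cdot)}\rangle-H^\rho(t,x)$ is at most $C\delta^{1/2}$. For $\tau\le1$ and $\delta=\tau^{2/5}/2$, the Burkholder inequality gives
\begin{align*}
\|H^\rho(t+\tau,x)-H^\rho(t,x)\|_{L^p}\le C\big(\delta^{1/2}+\tau\delta^{-2}+(\tau/\delta)^{1/2}\big)\le C\tau^{1/5},
\end{align*}
uniformly in $t$ and $x$. By Kolmogorov's criterion, the oscillations of $H^\rho$ on unit squares are bounded in every $L^p$. By the Borel--Cantelli lemma they are almost surely $o(|t|+x)$. So it suffices to consider integer times $n$.

Birkhoff's theorem gives $H^\rho(n,0)/n\to\Lambda_\rho$ as $|n|\to\infty$, where $\E\Lambda_\rho=\E H^\rho(1,0)$. The variables $\sup_x(|h^\rho_n(x)-\sigma(\rho)x|-\eps x)$ are identically distributed and integrable, hence almost surely $o(|n|)$. This proves the asymptotics.

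It remains to compute the mean. The variable $\log\langle\phi,e^{h^\rho_t}\rangle$ is integrable and its law does not depend on $t$. Therefore, for every $\phi$ as above,
\begin{align}\label{e:static}
\E\Lambda_\rho=\int d_\phi(h)\,\mu_\rho(dh).
\end{align}
Let $\rho>\rho_*$. Fix an even bump function $\psi$, take $\phi(y)=e^{-\rho(y-x)}\psi(y-x)$, and let $x\to\infty$. With $W$ a two-sided standard Brownian motion, Lemma~\ref{l:mu}(b) and (d) give
\begin{align*}
\E\Lambda_\rho=\frac12\,\E\Big[\frac{\langle\psi''-2\rho\psi'+\rho^2\psi,e^W\rangle}{\langle\psi,e^W\rangle}-\frac{\langle\psi^2,e^{2W}\rangle}{\langle\psi,e^W\rangle^2}\Big].
\end{align*}
The term containing $\psi'$ vanishes by reflection symmetry, so $\E\Lambda_\rho=c+\rho^2/2$. For fixed $\phi$, the right side of \eqref{e:static} is continuous in $\rho$ by Lemma~\ref{l:mu}(b). The formula therefore holds at $\rho_*$ as well.
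\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:shape}]
By Lemma~\ref{l:comp} and shift invariance, it suffices to treat $K_t(y):=G_{-t,0}(0,y)$. The same lemma gives $G_{-t,0}(0,y)\le CG_{-t,1}(0,y)$ for $t\ge1$. Hence, for deterministic $\nu$, neither the upper nor the lower limit of $t^{-1}\log\int K_t\,d\nu$ decreases when the noise is shifted by one time unit. The shift preserves the law of the noise and is ergodic, so both limits are almost surely constant.

Let $\overline\ell(\rho)$ and $\underline\ell(\rho)$ be these constants for $\nu=e^{\rho y}dy$. For $\rho>\rho_*$, equation \eqref{e:eternal} gives $\int K_t(y)e^{H^\rho(-t,y)}dy=1$. By Lemma~\ref{l:growth}, $\overline\ell(\rho-\eps)\le\Lambda_\rho\le\underline\ell(\rho+\eps)$ for every $\eps>0$. Taking expectations and using the continuity of $\lambda$, we find that almost surely
\begin{align}\label{e:tilt}
\log\int_0^\infty K_t(y)e^{\rho y}dy=\lambda(\rho)t+o(t),\qquad\rho>\rho_*.
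\end{align}
By monotonicity in $\rho$, this holds for all such $\rho$ at once.

Next let $\widetilde H$ be the solution $H^{\rho_*}$ built from the time-reversed noise. Then
\begin{align*}
e^{\widetilde H(t,y)}=\int_0^\infty G_{-t,0}(x,y)e^{\widetilde H(0,x)}dx.
\end{align*}
By Proposition~\ref{p:green}(c), $K_t\preceq e^{\widetilde H(t,\cdot)}$. Put $\kappa_t(y):=\log K_t(y)+\rho_*y$. Since $\sigma(\rho_*)=-\rho_*$, Lemma~\ref{l:growth} gives
\begin{align}\label{e:mono}
\kappa_t(y')\le\kappa_t(y)+o(t+y'),\qquad\text{uniformly in }y\le y'.
\end{align}
Lemma~\ref{l:comp} also gives $K_t(0)\le Ce^{\widetilde H(t,0)}$ for $t\ge1$. The constant $\limsup t^{-1}\log K_t(0)$ is thus bounded by a variable of mean $\lambda(\rho_*)$, so it is at most $\lambda(\rho_*)$. Together with \eqref{e:mono}, this proves \eqref{e:upper} for $\rho=\rho_*$, and for every $\rho$ when $y\le1$. For $\rho>\rho_*$ and $y\ge1$, restrict the integral in \eqref{e:tilt} to $[y-1,y]$ and use \eqref{e:mono}. This proves \eqref{e:upper}. Applying it to a fine finite grid of values of $\rho$ gives the upper bound in \eqref{e:shape}.

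For the lower bound, let $a>\rho_*$ and $0<\delta<a-\rho_*$. By \eqref{e:upper} with $\rho=a\pm\delta$,
\begin{align*}
\int_{|y-at|>\delta t}K_t(y)e^{ay}dy\le\exp\big(\lambda(a)t-\delta^2t/2+o(t)\big).
\end{align*}
Comparing with \eqref{e:tilt}, we find $y_t$ with $|y_t-at|\le\delta t$ and $\log K_t(y_t)\ge\lambda(a)t-ay_t-o(t)$. Apply \eqref{e:mono} with $y'=y_t$, and then let $\delta\to0$. For every $a'\in[0,a)$ this gives
\begin{align*}
\liminf_{t\to\infty}\ \inf_{y\le a't}\frac{\kappa_t(y)}t\ge\Phi_1(a)+\rho_*a.
\end{align*}
As a function of $a\ge0$, the right side is continuous, and it is constant on $[0,\rho_*]$. A fine finite grid of values $a>\rho_*$ now gives the lower bound in \eqref{e:shape}.
\end{proof}

\section{Convergence to Stationarity}\label{s:conv}

\subsection{The polymer endpoint}
We work on the event of Lemma~\ref{l:shape}. Let $P^x_{t,\nu}$ be the probability measure proportional to $G_{-t,0}(x,y)\nu(dy)$. We allow the initial data to depend on $t$.

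\begin{lemma}\label{l:laplace}
Let $\nu_t$ be nonzero positive Radon measures, and put $F_t(y):=\log\nu_t([0,y])$. For $x\ge0$ and $0\le a<b<\infty$,
\begin{align}
\log G_{-t,0}\nu_t(x)&\ge\sup_{y\le bt}\big(F_t(y)+\Phi_t(y)\big)-o(t),\label{e:L1}\\
\log\int_{[at,bt]}G_{-t,0}(x,y)\nu_t(dy)&\le\sup_{at\le y\le bt}\big(F_t(y)+\Phi_t(y)\big)+o(t).\label{e:L2}
\end{align}
If $F_t(y)\le C(t+y)$ for large $t$, then
\begin{align}\label{e:L3}
\lim_{b\to\infty}\limsup_{t\to\infty}\frac1t\log\int_{[bt,\infty)}G_{-t,0}(x,y)\nu_t(dy)=-\infty.
\end{align}
Suppose that $\nu_t$ is a fixed measure of effective slope $\rho$, or that $\nu_t=e^{h^\rho_{-t}(y)}dy$ and the conclusion of Lemma~\ref{l:growth} holds. Then $\log G_{-t,0}\nu_t(x)=\lambda(\rho)t+o(t)$, and $\max\{\rho_*,y/t\}\to\rho$ in probability under $P^x_{t,\nu_t}(dy)$.
\end{lemma}
\begin{proof}
For \eqref{e:L1}, integrate over $[0,y]$, and use \eqref{e:shape} and the fact that $\Phi_t$ is nonincreasing. For \eqref{e:L2}, cut $[at,bt]$ into $O(t)$ intervals of length at most one. On each of them $\Phi_t$ varies by a bounded amount. For \eqref{e:L3}, cut $[bt,\infty)$ into unit intervals and use \eqref{e:upper} with $\rho>C+2$.

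Under the last hypothesis, $F_t(y)\le\rho y+o(t+y)$. Also $F_t(y_t)\ge\rho y_t-o(t)$, where $y_t=\rho t$ if $\rho>\rho_*$, and $y_t$ is a large constant if $\rho=\rho_*$. Now $\rho s+\Phi_1(s)\le\lambda(\rho)$, with equality exactly when $\max\{\rho_*,s\}=\rho$. Both claims follow from \eqref{e:L1}--\eqref{e:L3}.
\end{proof}

Write $R_t(x;y):=R_t(x;\delta_y)$. This is nondecreasing in $y$ by Proposition~\ref{p:green}(c). Its mean under $P^0_{t,\nu}(dy)$ is $R_t(x;\nu)$, and the mean of its reciprocal under $P^x_{t,\nu}(dy)$ is $1/R_t(x;\nu)$. So for every $y\ge0$,
\begin{align}\label{e:sandwich}
R_t(x;y)\,P^0_{t,\nu}([y,\infty))\le R_t(x;\nu)\le\frac{R_t(x;y)}{P^x_{t,\nu}([0,y])}.
\end{align}

\subsection{One force--one solution}

\begin{proposition}\label{p:buse}
For each $\rho\ge\rho_*$, the profile $h_0^\rho$ almost surely equals a function $\hh^\rho$ of the noise before time $0$. If $\rho<\rho'$, then $\hh^\rho\le\hh^{\rho'}$ almost surely. For each $\rho$, almost surely and for all $x$,
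\begin{align}
\liminf_{t\to\infty}\log R_t(x;at)&\ge\hh^\rho(x)&&\text{if }a>\rho,\label{e:B1}\\
\limsup_{t\to\infty}\log R_t(x;at)&\le\hh^\rho(x)&&\text{if }\rho>\rho_*\text{ and }0\le a<\rho,\label{e:B2}\\
\lim_{t\to\infty}\log R_t(x;0)&=\hh^{\rho_*}(x).\label{e:B3}
\end{align}
\end{proposition}
\begin{proof}
For $\nu_t=e^{h^\rho_{-t}}dy$ we have $R_t(\cdot;\nu_t)=e^{h^\rho_0}$. So Lemma~\ref{l:laplace} and \eqref{e:sandwich} give \eqref{e:B1} and \eqref{e:B2} with $h_0^\rho$ in place of $\hh^\rho$. In particular, for $\rho<a<\rho'$,
\begin{align*}
h_0^\rho(x)\le\liminf_{t\to\infty}\log R_t(x;at)\le h_0^{\rho'}(x).
\end{align*}
By Lemma~\ref{l:mu}(b), $\E h_0^\rho(x)$ is continuous in $\rho$. Hence $h_0^\rho(x)$ almost surely equals the infimum of the middle term over $a>\rho$. This is a function of the noise before time $0$.

We turn to \eqref{e:B3}, and write $H=H^{\rho_*}$ and $h_j=h_j^{\rho_*}$ for integer times $j$. By \eqref{e:min}, the ratio $G_{s,j}(\cdot,0)/G_{s,j}(0,0)$ increases to a limit $N_j$ as $s\to-\infty$. Moreover $e^{h_j}/N_j$ is nondecreasing and at least one. The variables
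\begin{align*}
\eta_j:=\log\frac{\int G_{j,j+1}(0,z)e^{h_j(z)}dz}{\int G_{j,j+1}(0,z)N_j(z)dz}
\end{align*}
are nonnegative and identically distributed. For $s<j$ put $r_{s,j}:=H(j,0)-H(s,0)-\log G_{s,j}(0,0)$. The numerator in $\eta_j$ is $e^{H(j+1,0)-H(j,0)}$, and the denominator is at least $G_{s,j+1}(0,0)/G_{s,j}(0,0)$. So $\eta_j\le r_{s,j+1}-r_{s,j}$, and
\begin{align*}
\sum_{j=-n+1}^{-1}\eta_j\le r_{-n,0}-r_{-n,-n+1}.
\end{align*}
Both $H(0,0)-H(-n,0)$ and $\log G_{-n,0}(0,0)$ equal $\lambda(\rho_*)n+o(n)$, by Lemma~\ref{l:laplace} and \eqref{e:shape} respectively. Thus $r_{-n,0}=o(n)$. The law of $r_{-n,-n+1}$ does not depend on $n$. It follows that the average of the $\eta_j$ tends to zero in probability. By bounded convergence, $\E\min\{\eta_0,1\}=0$. Hence $N_0=e^{h_0}$ almost everywhere. Their ratio is nondecreasing and at least one, so they agree everywhere.
\end{proof}

Combining Proposition~\ref{p:buse} with \eqref{e:sandwich} gives the following.

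\begin{corollary}\label{c:bounds}
Almost surely, the following hold for all $x\ge0$, all rational $\rho>\rho_*$, all $\nu$, and along any sequence $t\to\infty$ for which $G_{-t,0}\nu$ is finite.
\begin{enumerate}
\item[(a)] If $P^0_{t,\nu}([at,\infty))\to1$ for some $a>\rho$, then $\liminf\log R_t(x;\nu)\ge\hh^\rho(x)$.
\item[(b)] If $P^x_{t,\nu}([0,at])\to1$ for some $a<\rho$, then $\limsup\log R_t(x;\nu)\le\hh^\rho(x)$.
\item[(c)] In every case, $\liminf\log R_t(x;\nu)\ge\hh^{\rho_*}(x)$.
\end{enumerate}
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{t:main}(3)]
Fix $\rho\ge\rho_*$. The variables $\hh^{\rho'}(x)$ are monotone in $\rho'$, and their means are continuous. So almost surely, for all rational $x$, we have $\hh^{\rho'}(x)\to\hh^\rho(x)$ as $\rho'\to\rho$ through the rationals. Work on this event and on that of Corollary~\ref{c:bounds}. Let $\nu$ have effective slope $\rho$, and let $x$ be rational.

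Lemma~\ref{l:laplace} and Corollary~\ref{c:bounds}(b) give $\limsup\log R_t(x;\nu)\le\hh^\rho(x)$. The matching lower bound follows from part (a) of the corollary if $\rho>\rho_*$, and from part (c) if $\rho=\rho_*$. By \eqref{e:min}, the functions $R_t(\cdot;\nu)/R_1(\cdot;0)$ are nondecreasing for $t\ge1$. They converge on a dense set, which contains $0$, to a continuous function. They therefore converge locally uniformly.
\end{proof}

\subsection{Proof of Theorem~\ref{t:tech}}
Put $\overline m(\rho):=\E\varphi(\hh^\rho)$. This function is continuous. It is strictly increasing, because the $\hh^\rho$ are ordered and have distinct asymptotic slopes. It tends to $1$ as $\rho\to\infty$. Indeed, in Definition~\ref{d:Q},
\[
e^{h_1(x)}\ge\gamma\int_{x/2}^xe^{B_1(y)+B_2(x)-B_2(y)}dy,
\]
where the exponent has nonnegative mean and $\gamma\to\infty$ in probability.

By Corollary~\ref{c:bounds}(c) and Fatou's lemma, the limit in the hypothesis is at least $\overline m(\rho_*)$. It therefore equals $\overline m(\beta)$ for some $\beta\in[\rho_*,\infty)$. We show that $\beta$ is the effective slope. Write $F(y):=\log\nu([0,y])$, which is nondecreasing and upper semicontinuous.

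If $0<\theta<\theta'$ and $s_k\to\infty$, then the average of $m_\nu$ over the window $[\theta s_k,\theta's_k]$ tends to $\overline m(\beta)$. So these windows contain times at which $m_\nu\le\overline m(\beta)+o(1)$, and times at which $m_\nu\ge\overline m(\beta)-o(1)$. By Corollary~\ref{c:bounds} and Fatou's lemma, neither of the following can hold almost surely along every deterministic sequence of times in the windows:
\begin{align}
P^0_{t,\nu}([at,\infty))&\to1,&&\text{for a fixed }a>\beta;\label{e:fast}\\
P^x_{t,\nu}([0,at])&\to1\text{ for all }x,&&\text{for a fixed }a\in(\rho_*,\beta).\label{e:slow}
\end{align}

\emph{Upper bound.} Suppose that $\limsup F(y)/y>\rho>\beta$. Let $y_k$ maximize $F(y)-\rho y$ on $[0,k]$. Then $y_k\to\infty$. Fix $\beta<a<a'<\rho$, and let $t\in[y_k/\rho,\,y_k/a']$. By \eqref{e:dPhi}, the function $\psi(s):=\rho s+\Phi_1(s)$ is strictly increasing on $[0,\rho]$. If $y\le at$, then $y\le y_k$, and so
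\begin{align*}
F(y)+\Phi_t(y)\le F(y_k)-\rho y_k+t\psi(a)\le F(y_k)+\Phi_t(y_k)-t\big(\psi(a')-\psi(a)\big).
\end{align*}
By \eqref{e:L1} and \eqref{e:L2}, this implies \eqref{e:fast}, a contradiction. Hence $\limsup F(y)/y\le\beta$. If $\beta=\rho_*$, the proof is complete.

\emph{Lower bound.} Let $\beta>\rho_*$, and put $M(t):=\sup_{y\ge0}(F(y)+\Phi_t(y))$ for $t\ge1$. By the upper bound, $M$ is finite and continuous, and the supremum is attained at a point $y_t=O(t)$. Also $M(t)\ge\lambda(\rho_*)t-C$.

Suppose that $\liminf M(t)/t<\lambda(\rho)$ for some $\rho\in(\rho_*,\beta)$. Let $t_k$ minimize $M(t)-\lambda(\rho)t$ on $[1,k]$. Then $t_k\to\infty$. Fix $\rho<a_1<a_2<a<\beta$, and let $t\in[t_ka_1/a,\,t_ka_1/a_2]$. If $y\ge at$, then $y\ge a_1t_k$. So \eqref{e:dPhi} and the choice of $t_k$ give
\begin{align*}
F(y)+\Phi_t(y)\le M(t_k)-\lambda(a_1)(t_k-t)\le M(t)-\big(\lambda(a_1)-\lambda(\rho)\big)(t_k-t).
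\end{align*}
Here $t_k-t\ge(a_2/a_1-1)t$. By \eqref{e:L1}--\eqref{e:L3}, this implies \eqref{e:slow}, a contradiction. Therefore
\begin{align*}
\lambda(\beta)t-o(t)\le M(t)=\big[F(y_t)-\beta y_t\big]+\big[\beta y_t+\Phi_t(y_t)\big].
\end{align*}
The first bracket is at most $o(t)$, and the second is at most $\lambda(\beta)t$. So both bounds are attained up to $o(t)$. For the second bracket this forces $y_t/t\to\beta$. The first then gives $F(y_t)/y_t\to\beta$. Since $F$ is nondecreasing and $t$ ranges over all large real numbers, $F(y)/y\to\beta$.\qed

\section{A Continuous Matrix Product Ansatz}\label{s:mpa}

We prove Theorems~\ref{t:joint} and~\ref{t:finite} together, in two parallel settings. In setting (I), $L<\infty$, $N=2$ and $(h_1,h_2)\sim\Q_{L;u,v}$. In setting (H), $L=\infty$, $N=2k$, and $h_1,\dots,h_N$ are as in Theorem~\ref{t:joint}. Define an upper triangular matrix $g(x)$ by
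\begin{align}\label{e:g}
g_{i\alpha}(x)=e^{h_i(x)}\Big(\delta_{i\alpha}+\int_0^xe^{-h_i(y)}g_{i+1,\alpha}(y)dy\Big),\qquad g_{N+1,\alpha}:=0,
\end{align}
and let $z(x)$ be its first row. Take $\ell=L$ in (I), and any finite $\ell$ in (H). By Lemma~\ref{l:mu}(a), the density of $(h_1,\dots,h_N)$ on $[0,\ell]$ with respect to Wiener measure is a constant times $V(g(\ell))$, where
\begin{align*}
V(g):=\prod_{j=1}^{N/2}\Big(\frac{g_{2j-1,2j-1}}{g_{2j,2j}}\Big)^u\,\omega_j\Big(\frac{g_{2j-1,2j}}{g_{2j,2j}}\Big).
\end{align*}
Here $\omega_1(s)=s^{-(u+v)}$ in (I), and $\omega_j=\omega_{\rho_j}$ in (H).

In this section $Z$ denotes a row vector of functions. Its initial value, a space $\mathcal D$ of smooth test functions, and a group $\mathcal A$ are as follows.
\begin{enumerate}
\item[(I)] $Z=\big(z_1,\,z_2g_{11}(L)/g_{12}(L)\big)=\big(e^{h_1},\,e^{h_1}I/I(L)\big)$. The space $\mathcal D$ consists of the pairs $(\phi,\psi)$ with
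\begin{align}\label{e:bc}
\psi(0)=\psi(L)=0,\qquad\phi'(0)=(u-\tfrac12)\phi(0),\qquad\phi'(L)+\psi'(L)=(\tfrac12-v)\phi(L).
\end{align}
The group $\mathcal A$ consists of the positive scalars.
\item[(H)] $Z=(z_1,z_3,\dots,z_{2k-1})$. The space $\mathcal D$ consists of the compactly supported $\phi:[0,\infty)\to\R^k$ with $\phi'(0)=(u-\frac12)\phi(0)$. The group $\mathcal A$ consists of the upper triangular $k\times k$ matrices with positive diagonal.
\end{enumerate}
The weak form of \eqref{e:she} and \eqref{e:sharp} in (I), and of $k$ copies of \eqref{e:she} in (H), is
\begin{align}\label{e:weak}
d\langle\phi,Z\rangle=\tfrac12\langle\phi'',Z\rangle dt+\int\phi\cdot Z\ \xi(dt,dx),\qquad\phi\in\mathcal D.
\end{align}
We consider solutions that satisfy $\E|Z(t,x)|^2\le Ce^{Cx}$ after localization by stopping times. For a scalar equation, such a weak solution is mild, and it is unique by the usual Gronwall argument \cite{CS18,Par19}. In (I), apply this to the difference of two solutions: first to its first component with Robin conditions, and then to its second with Dirichlet conditions. Existence in (I) follows by Picard iteration, since the heat kernel of the system is dominated by the Robin kernel. Equation \eqref{e:weak} commutes with $Z\mapsto Za$ for $a\in\mathcal A$.

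We normalize by setting $\widehat Z:=Z\,a(Z)^{-1}$. In (I), $a(Z):=\langle\chi,Z_1\rangle$ for a bump function $\chi$ in $(0,L)$. In (H), take bump functions $\chi_i$ on $[2i-1,2i]$. Factor the matrix $(\langle\chi_i,Z_j\rangle)_{i,j\le k}$ as a lower unitriangular matrix times $a(Z)\in\mathcal A$. In both settings $\widehat Z$ is invariant under $\mathcal A$.

This factorization exists because the leading principal minors are positive. To see this, apply the Lindstr\"om--Gessel--Viennot formula to \eqref{e:g}. For $x_1<\dots<x_j$, it writes $\det(z_{2l-1}(x_i))_{i,l\le j}$ as an integral over nonintersecting paths. The integrand is the exponential of a sum of boundedly many increments of the $h_i$. For $h=0$, the determinant is a positive multiple of $\prod_{i<l}(x_l^2-x_i^2)$. So each minor is at least $C^{-1}\exp(-C\max_i\sup_{[0,2k]}|h_i|)$, and has all negative moments. With H\"older's inequality, this also gives $\E|\widehat Z(x)|^2\le Ce^{Cx}$.

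\begin{proposition}\label{p:stat}
In both settings, if $Z(t)$ solves \eqref{e:weak} with the initial value above, then the law of $\widehat Z(t)$ does not depend on $t$.
\end{proposition}

In setting (I) this is Theorem~\ref{t:finite}. We deduce Theorem~\ref{t:joint} before proving the proposition.

\begin{proof}[Proof of Theorem~\ref{t:joint}]
Say that $f>0$ has rate $s$ if $x^{-1}\log f(x)\to s$. By Lemma~\ref{l:mu}(c), if $j<k$ and $f$ has rate $s\in(-\rho_j,\rho_j)$, then $T_jf$ is finite and has rate $s$. So $U_j$ is well defined and has rate $\sigma(\rho_j)$.

Let $S_j$ be the operator obtained from $T_j$ by replacing $\int_x^\infty$ with $\int_0^x$. Then $T_jf+S_jf$ is a multiple of $e^{h_{2j-1}}$, and $Z_j=S_1\cdots S_{j-1}e^{h_{2j-1}}$ by \eqref{e:g}. By induction,
\[
\mathcal E_j:=\operatorname{span}(Z_1,\dots,Z_j)=\operatorname{span}(U_1,\dots,U_j).
\]
By Proposition~\ref{p:stat}, the equation preserves the law of the flag $\mathcal E_1\subset\dots\subset\mathcal E_k$.

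The multiples of $U_j$ are the only $f\in\mathcal E_j$ with $\int e^{-\rho x}|f(x)|dx<\infty$ for all $\rho>\rho_j$. So $U_j/U_j(0)$ is a measurable function of the flag. A first moment bound shows that $G_{0,t}U_j$ almost surely has the same integrability property. After normalization it is therefore the same function of the evolved flag. Hence the law of $(\log U_j-\log U_j(0))_j$ is jointly stationary. Since $U_j$ has effective slope $\rho_j$, Theorem~\ref{t:main}(3) identifies this law with that of $(\hh^{\rho_j})_j$.

Permuting or repeating coordinates preserves joint stationarity, and so does mixing. Conversely, each marginal of a jointly stationary measure is stationary. By Theorem~\ref{t:main}(1), each coordinate then almost surely has an effective slope. Letting $t\to\infty$ and using Theorem~\ref{t:main}(3) exhibits the measure as a mixture of the stated kind.
\end{proof}

\subsection{The bulk relations}
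On functions of an upper triangular matrix $g$, put $\sE_{ij}:=\sum_{\alpha\ge j}g_{j\alpha}\,\partial/\partial g_{i\alpha}$ for $i\le j$, and $\sP_i:=\sE_{ii}$. These vector fields generate left multiplication by elementary matrices. Define
\begin{align*}
\sQ&:=\frac12\sum_i\sP_i^2+\sum_i\sE_{i,i+1},\\
\sX&:=\sum_i\Big(\frac{\sP_i^3}3-\frac{\sP_i}{12}\Big)+\sum_i\sE_{i,i+1}(\sP_i+\sP_{i+1})+\sum_i\sE_{i,i+2}.
\end{align*}
Under Wiener measure, $x\mapsto g(x)$ is a diffusion with generator $\sQ$. We regard $g_{i\alpha}$ as a multiplication operator, equal to zero if $i>N$.

\begin{lemma}\label{l:alg}
We have $[\sQ,g_{1\alpha}]=g_{1\alpha}(\sP_1+\frac12)+g_{2\alpha}$, and
\begin{align*}
[[\sQ,g_{1\alpha}],g_{1\beta}]=g_{1\alpha}g_{1\beta},\qquad[\sQ,[\sQ,g_{1\alpha}]]=[\sX,g_{1\alpha}],\qquad[\sX,\sQ]=0.
\end{align*}
\end{lemma}
\begin{proof}
We have $[\sE_{ij},g_{l\alpha}]=\delta_{il}g_{j\alpha}$ and $[\sE_{ij},\sE_{lm}]=\delta_{im}\sE_{lj}-\delta_{lj}\sE_{im}$. Thus $[\sQ,g_{i\alpha}]=g_{i\alpha}(\sP_i+\frac12)+g_{i+1,\alpha}$ and $[\sQ,\sP_1]=\sE_{12}$. The first two identities follow. Both sides of the third equal
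\[
g_{1\alpha}\big((\sP_1+\tfrac12)^2+\sE_{12}\big)+g_{2\alpha}(\sP_1+\sP_2+1)+g_{3\alpha}.
\]
For the last, write $\sQ=\sQ_0+\sQ_1$ and $\sX=\sX_0+\sX_1+\sX_2$, with the sums in the order displayed. Then
\begin{align*}
[\sX_0,\sQ_1]&=\sum_i\sE_{i,i+1}(\sP_i+\sP_{i+1})(\sP_{i+1}-\sP_i+1)=-[\sX_1,\sQ_0],\\
[\sX_1,\sQ_1]&=\sum_i\sE_{i,i+2}(\sP_{i+2}-\sP_i+1)=-[\sX_2,\sQ_0].
\end{align*}
Finally, $[\sX_0,\sQ_0]=0$ and $[\sX_2,\sQ_1]=\sum_i\sE_{i-1,i+2}-\sum_i\sE_{i,i+3}=0$.
\end{proof}

Let $\phi_1,\dots,\phi_n:[0,\ell]\to\R^N$ be smooth, and put $Y:=(\langle\phi_m,z\rangle)_{m\le n}$. On functions of $(g,y)$, with $y\in\R^n$, define
\begin{align*}
\sD_x:=\sum_{m,\alpha}\phi_{m\alpha}(x)\,g_{1\alpha}\,\partial_{y_m},\qquad\sJ_x:=\sD_x'-[\sQ,\sD_x]-\sX,
\end{align*}
where a prime denotes a derivative in $x$.

Call $\Theta(g,y)$ \emph{tame} if there are finitely many polynomials $d_i(g,y)$ with two properties. First, under Wiener measure each $d_i(g(\ell),Y)$ is positive and has all negative moments. Second, $\Theta$ is smooth where all the $d_i$ are positive, and there $\Theta$ and each of its derivatives are bounded by a power of $2+|g|+|y|+\sum_id_i^{-1}$. For $(g_0,y)$ near $(\mathrm{Id},0)$, put
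\[
\Theta^0(g_0,y):=\Theta\big(g(\ell)g_0,\ y+(\langle\phi_m,zg_0\rangle)_m\big).
\]

\begin{lemma}\label{l:flux}
Let $\Theta$ be tame. Under Wiener measure, with derivatives of $\Theta$ evaluated at $(g(\ell),Y)$,
\begin{align}\label{e:flux}
\E\Big[\sum_m\langle\phi_m'',z\rangle\,\partial_{y_m}\Theta+\sum_{m,l}\langle\phi_m\cdot z,\phi_l\cdot z\rangle\,\partial_{y_m}\partial_{y_l}\Theta\Big]=\E[\sJ_\ell\Theta]-\E[\sJ_0\Theta^0(\mathrm{Id},0)].
\end{align}
\end{lemma}
\begin{proof}
Put $\mathsf L:=\partial_x+\sQ+\sD$. Since $[\sD,\sD']=0$, Lemma~\ref{l:alg} gives
\begin{align*}
[\mathsf L,\sJ]=\sD''+[[\sQ,\sD],\sD]+[\sX,\sD]-[\sQ,[\sQ,\sD]]+[\sX,\sQ]=\sD''+\sD^2.
\end{align*}
Suppose first that $\Theta$ is smooth everywhere, with polynomially bounded derivatives. Let $Y_m(x):=\int_0^x\phi_m\cdot z$. The pair $(g(x),Y(x))$ solves a linear stochastic differential equation with generator $\sQ+\sD_x$. Let $w(x,g,y)$ be the expectation of $\Theta(g(\ell),Y(\ell))$ when this equation starts from $(g,y)$ at position $x$. Then $w$ is smooth with polynomially bounded derivatives, and $\mathsf Lw=0$. Also $w(\ell,\cdot)=\Theta$ and $w(0,\cdot)=\E\Theta^0$.

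It follows that $\mathsf L(\sJ w)=(\sD''+\sD^2)w$. By Dynkin's formula, the right side of \eqref{e:flux} equals
\[
\E\int_0^\ell\big(\sD_x''+\sD_x^2\big)w\,\big(x,g(x),Y(x)\big)\,dx.
\]
The $y$-derivatives of $w$ are conditional expectations of those of $\Theta$, so this is the left side of \eqref{e:flux}.

For tame $\Theta$, apply this case to $\Theta\prod_i\zeta(d_i/\eps)$, where $\zeta$ is smooth, vanishes on $(-\infty,1]$, and equals one on $[2,\infty)$. The derivatives of these functions obey the tameness bounds uniformly in $\eps\le1$. Dominated convergence as $\eps\to0$ completes the proof.
\end{proof}

\subsection{The boundary relations}
For a cylinder function $\mathcal F(Z)=f(\langle\phi_1,Z\rangle,\dots,\langle\phi_n,Z\rangle)$ with $\phi_m\in\mathcal D$, the drift and the noise coefficient under \eqref{e:weak} are
\begin{align*}
\mathcal G\mathcal F:=\frac12\sum_m\langle\phi_m'',Z\rangle\partial_mf+\frac12\sum_{m,l}\langle\phi_m\cdot Z,\phi_l\cdot Z\rangle\partial_m\partial_lf,\qquad\mathcal S\mathcal F:=\sum_m(\phi_m\cdot Z)\,\partial_mf.
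\end{align*}
For $\phi\in\mathcal D$, the functional $\langle\phi,\widehat Z\rangle$ is a rational cylinder function that is invariant under $\mathcal A$.

\begin{lemma}\label{l:inf}
Let $\mathcal F$ be a smooth, compactly supported function of finitely many $\langle\phi,\widehat Z\rangle$ with $\phi\in\mathcal D$. Then $\E\,\mathcal G\mathcal F(Z)=0$ in both settings.
\end{lemma}
\begin{proof}
Write $\mathcal F$ in terms of $f$ as above. In (H), take $\ell$ beyond the supports of all the test functions, place these functions in the odd coordinates of $\R^N$, and put $\Theta(g,y):=V(g)f(y)$. In (I), split each test function $(\phi_m,\psi_m)$ into $(\phi_m,0)$ and $(0,\psi_m)$, with variables $y_m$ and $\tilde y_m$, and put $\Theta:=V(g)f(y+\tilde y\,g_{11}/g_{12})$. In both settings $\Theta$ is tame, and the left side of \eqref{e:flux} is a positive multiple of $\E\,\mathcal G\mathcal F(Z)$. We show that both integrands on the right side vanish.

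\emph{The end $x=\ell$.} As a function of $g$, $\Theta$ depends only on the diagonal $2\times2$ blocks, and it does not change when a block is multiplied by a positive constant. By the first property, every term of $\sX$ containing an $\sE_{ij}$ with $i,j$ in different blocks annihilates $\Theta$. The remaining terms, grouped by block, have the right factor $\sP_{2j-1}+\sP_{2j}$. By the second property, they annihilate $\Theta$ too. So $\sX\Theta=0$.

In (H) we have $\sD_\ell=\sD'_\ell=0$. In (I) we have $\sP_1V=-vV$, $\sP_1(g_{11}/g_{12})=0$ and $g_{21}=0$. So Lemma~\ref{l:alg} and \eqref{e:bc} give
\[
(\sD_L'-[\sQ,\sD_L])\Theta=g_{11}V\sum_m\big(\phi_m'(L)+\psi_m'(L)-(\tfrac12-v)\phi_m(L)\big)\partial_mf=0.
\]

\emph{The end $x=0$.} Put $W(g_0):=\Theta^0(g_0,0)$. Let $\kappa$ be upper triangular with positive diagonal, and with $\kappa_{ij}=0$ whenever $j-i$ is odd. Replacing $g_0$ by $g_0\kappa$ multiplies the argument of $\mathcal F$ by an element of $\mathcal A$. This element is $\kappa_{11}$ in (I), and the submatrix of $\kappa$ with odd indices in (H). The form of $V$ therefore gives
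\begin{align*}
W(g_0\kappa)=W(g_0)\prod_j(\kappa_{2j-1,2j-1}/\kappa_{2j,2j})^u.
\end{align*}
At $g_0=\mathrm{Id}$, it follows that $\sP_i^rW=((-1)^{i+1}u)^rW$ and $\sE_{i,i+2}W=0$. Hence $\sX_0W=\sX_2W=0$ there. The diagonal matrix that scales coordinates $i$ and $i+1$ by a common factor commutes with the $(i,i+1)$ elementary matrix, and multiplying by it on the right leaves $W$ unchanged. So $\sX_1W=0$ at $\mathrm{Id}$ as well.

At $g_0=\mathrm{Id}$ we have $g_{1\alpha}=\delta_{1\alpha}$ and $g_{2\alpha}=\delta_{2\alpha}$. Every $\R^N$-valued test function in use satisfies $\phi_{m2}(0)=0$ and $\phi_{m1}'(0)=(u-\frac12)\phi_{m1}(0)$. Thus, at $(\mathrm{Id},0)$,
\[
(\sD_0'-[\sQ,\sD_0])\Theta^0=(u-1-\sP_1)\sum_m\phi_{m1}(0)\,\partial_{y_m}\Theta^0.
\]
The last sum is $V$ times the derivative of $\mathcal F$ in the direction $(\delta_0,0,\dots,0)$. For $g_0=\operatorname{diag}(s,1,\dots,1)$, the factor $V$ scales as $s^u$. The derivative scales as $s^{-1}$, because $\mathcal F$ is invariant under $\mathcal A$. So $\sP_1$ acts as $u-1$, and the expression vanishes.
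\end{proof}

\subsection{Proof of Proposition~\ref{p:stat}}
We use the following version of Echeverr\'ia's criterion \cite{Ech82}. It is a known consequence of Trevisan's superposition principle \cite{Tre16}, and Appendix~\ref{a:tech} recalls the deduction.

\begin{lemma}\label{l:super}
Let $\mathsf G=\frac12\sum a_{ml}\partial_m\partial_l+\sum b_m\partial_m$ have Borel coefficients on $\R^{\mathbb N}$, with $(a_{ml})$ symmetric and nonnegative definite. Let $\mu$ be a probability measure under which every coefficient has all moments. Suppose that $\int\mathsf Gf\,d\mu=0$ for all $n$ and all $f\in C_c^\infty(\R^n)$. Then, on every bounded time interval, the martingale problem for $\mathsf G$ has a continuous solution whose one-time marginals all equal $\mu$.
\end{lemma}

Choose a sequence $\phi_m\in\mathcal D$ such that each element of $\mathcal D$ is a $C^2$ limit of linear combinations of the $\phi_m$, with uniformly bounded supports. In (H), take a scalar sequence times each of the coordinate vectors. The coordinates $\mathcal F_m:=\langle\phi_m,\widehat Z\rangle$ determine $\widehat Z$ in a Borel way.

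Since \eqref{e:weak} commutes with $\mathcal A$, the quantities $\mathcal G\mathcal F_m$, $\mathcal S\mathcal F_m$, $(\mathcal Ga)a^{-1}$ and $(\mathcal Sa)a^{-1}$ depend only on $\widehat Z$. Here $a=a(Z)$. They have all moments, the noise coefficients being measured in $L^2(dx)$. Lemmas~\ref{l:inf} and~\ref{l:super} give a process $\widehat Z(t)$ of constant law whose coordinates solve the corresponding martingale problem. By the martingale representation theorem \cite[Theorem 8.2]{DPZ14}, an extension of the probability space carries a white noise $\xi$, independent of $\widehat Z(0)$, such that
\[
d\mathcal F_m=\mathcal G\mathcal F_m\,dt+\int\mathcal S\mathcal F_m\ \xi(dt,dx).
\]
With coefficients evaluated at $\widehat Z(t)$, define $a_t\in\mathcal A$ by the linear equation
\[
da_t=\Big((\mathcal Ga)a^{-1}dt+\int(\mathcal Sa)a^{-1}\,\xi(dt,dx)\Big)a_t,\qquad a_0=\mathrm{Id},
\]
and put $Z(t):=\widehat Z(t)a_t$.

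Each $\langle\phi_m,Z\rangle$ is a bilinear function of $a$ and of finitely many $\mathcal F_l$. The operators $\mathcal G$ and $\mathcal S$ obey the same product rule as the drift and noise terms in It\^o's formula. So $\langle\phi_m,Z(t)\rangle$ has drift $\frac12\langle\phi_m'',Z\rangle$ and noise coefficient $\phi_m\cdot Z$. Stopping when $|a_t|$ is large gives the required second moment bound, and \eqref{e:weak} extends to all of $\mathcal D$ by density. By uniqueness, $Z(t)$ is the solution started from $\widehat Z(0)$. Its normalization $\widehat Z(t)$ has constant law.\qed

\appendix
\section{Technical Lemmas}\label{a:tech}

\begin{proof}[Proof of Proposition~\ref{p:green}]
The chaos expansion gives the statements about shifts, reversal and mild solutions, and it gives (b) for fixed arguments. For times in a compact subset of $\{s<t\}$, the $L^p$ norms of $G$ have Gaussian decay in $x-y$, and $G$ is H\"older continuous in $L^p$. See \cite[Section 4]{Par19} and \cite[Section 2]{GT24}, and \cite{AJRS22} for the full line. Kolmogorov's criterion gives a continuous version whose suprema over unit boxes also have Gaussian decay in mean. Both sides of (b) are then continuous, so (b) holds for all arguments at once.

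For (c), let $(e_j)\subset C_c^\infty(0,\infty)$ be an orthonormal basis of $L^2$, and let $W_j$ be the Brownian motion obtained by testing $\xi$ against $e_j$. Let $p$ be the Robin heat kernel, and let $X$ be its bridge from $y$ to $x$. Comparing chaos expansions shows that the conditional expectation of $G_{s,t}(x,y)$ given $W_1,\dots,W_n$ is
\[
p_{t-s}(x,y)\,\E_X\exp\sum_{j\le n}\Big(\int_s^te_j(X_r)dW_j(r)-\frac12\int_s^te_j(X_r)^2dr\Big).
\]
This is the $L^2$ limit of the kernels obtained by freezing $X_r$ on the intervals of a fine partition. Each such kernel is a composition of heat kernels and multiplications by positive functions. The heat kernel satisfies (c) by \cite{KMG59}, and the Cauchy--Binet formula shows that compositions do too. Letting the mesh tend to zero and then $n\to\infty$ proves (c) and $G\ge0$ for fixed arguments. Continuity extends both to all arguments.

By Mueller's theorem \cite{Mue91}, in the Robin form of \cite{CS18}, almost surely $G_{r,t}\phi(x)>0$ for all $t>r$ and $x\ge0$. This holds at once for all rational $r$ and for one bump function $\phi$ on each rational interval. By time reversal, $G_{s,r}(\cdot,y)$ is never identically zero when $r$ is rational and $s<r$. It therefore dominates a positive multiple of one of the $\phi$. Now (b) gives strict positivity.
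\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:mu}]
Put $A(x):=\int_0^xe^{B_1-B_2}$ and $b:=\gamma A'/(1+\gamma A)$. Then $e^{-\Delta}=A'/(1+\gamma A)^2$. Hence $1-\gamma I=(1+\gamma A)^{-1}$ and $b=\gamma e^{-\Delta}/(1-\gamma I)$.

(a) Given $\gamma$, the processes $h_1$ and $h_2$ have drifts $b-\rho$ and $\rho-b$. Also $db=-b\,d\Delta+(b+b^2)dx$ and $\int_0^\ell b=-\log(1-\gamma I(\ell))$. By Girsanov's theorem, localized to $\gamma I<1$, the conditional density is
\[
\exp\big(\gamma-b(\ell)-\rho\Delta(\ell)-\rho^2\ell\big)\,\big(1-\gamma I(\ell)\big)^{-2\rho-1}\,\mathbf 1_{\{\gamma I(\ell)<1\}}.
\]
If $u+\rho=0$, this is the claim. Otherwise, integrate against the gamma density and change variables from $\gamma$ to $b=b(\ell)$. With $s=e^{\Delta(\ell)}I(\ell)$ we have
\[
\gamma=\frac{be^{\Delta(\ell)}}{1+bs},\qquad1-\gamma I(\ell)=\frac1{1+bs},\qquad\frac{d\gamma}\gamma=\frac{db}{b(1+bs)},
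\]
and the stated formula follows.

(b) Write $B_i^x:=B_i(x+\cdot)-B_i(x)$. Then
\begin{align}\label{e:restart}
h_1(x+y)-h_1(x)=B_2^x(y)+\log\Big(1+b(x)\int_0^ye^{B_1^x-B_2^x}\Big).
\end{align}
We have $b(x)\le\gamma A'(x)$, and $b(x)\le A'(x)/\int_{x-1}^xA'$ for $x\ge1$. So the moments of $b(x)$ are bounded uniformly in $x$, and both estimates follow. Weak continuity is clear from Definition~\ref{d:Q}.

(c) For each $\eps>0$ there is an integrable $M$ such that $|B_1(x)-\rho x|+|B_2(x)+\rho x|\le\eps x+M$ for all $x$. If $\gamma=0$, then $h_1=B_2$ and $\sigma(\rho)=-\rho$. Otherwise $\sigma(\rho)=\rho$, the variable $\log\gamma$ is integrable, and
\[
|\log(1+\gamma A(x))-2\rho x|\le2\eps x+M+|\log\gamma|+C_\eps.
\]
This proves the claim for $h_1$. The claim for $h_2$ follows from $h_1+h_2=B_1+B_2$.

(d) By time reversal and Dufresne's identity \cite{Duf90}, $b(x)$ converges in law to a gamma variable of shape $2\rho$. It is independent of $(B_1^x,B_2^x)$. By \eqref{e:restart}, the limiting process is $h_1$ with $u$ replaced by $\rho$. For $u=\rho$, the density in (a) is $e^{\rho\Delta(\ell)-\rho^2\ell}$, under which $h_1$ is a Brownian motion with drift $\rho$.
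\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:super}]
On $\R^n$, the statement is a special case of \cite[Theorem 2.5]{Tre16}, which requires only integrable Borel coefficients. Apply it to the law of the first $n$ coordinates, replacing each coefficient by its conditional expectation given those coordinates. Call the resulting operator $\mathsf G_n$. The moment assumption and Kolmogorov's criterion make the resulting processes tight, and every limit point has one-time marginals $\mu$.

Given $f$ and $\eps>0$, choose a bounded continuous cylinder function $\psi$ with $\|\mathsf Gf-\psi\|_{L^1(\mu)}<\eps$. Then $\|\mathsf G_nf-\psi\|_{L^1(\mu)}<\eps$ for all large $n$. Replacing the generator by $\psi$ therefore changes the martingale identities by $O(\eps)$, both for large $n$ and in the limit. Letting $n\to\infty$ and then $\eps\to0$ shows that every limit point solves the martingale problem.
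\end{proof}

\end{document}
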